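\documentclass[11pt,a4paper]{article}
\usepackage[vmargin=24mm,hmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dm}{\,\mathrm{d}m}
\newcommand{\da}{\,\mathrm{d}a}
\newcommand{\ds}{\,\mathrm{d}s}
\newcommand{\E}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]

\begin{document}

\centerline{\Large\bf Finite-time density blow-up for the 2D barotropic}
\smallskip
\centerline{\Large\bf compressible Navier--Stokes equations with}
\smallskip
\centerline{\Large\bf bounded bulk viscosity}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
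\end{center}

{\bf Abstract:}~~%
The two-dimensional compressible Navier--Stokes equations with constant shear viscosity and pressure $\rho^\gamma$ are globally well posed for large data when the bulk viscosity is $\rho^\beta$, $\beta\geq1$. We prove that this fails for a broad class of smooth bounded bulk viscosities. For every $\gamma>1$, adding a sufficiently high hump of any prescribed shape to a constant bulk viscosity produces strong solutions whose density and velocity become infinite in finite time. There is no force and no boundary, and the data are compactly supported and of class $C^N$, with $N$ as large as we wish. The class includes $K\rho/(1+\rho^2)$ for large $K$, and the laws $\rho^\beta$ cut off at any sufficiently large density. The singularity is an infinite cascade of concentric rings, each of which drives a lighter ring to a higher speed through a layer of very viscous gas.

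{\vskip 1mm
{\bf AMS Subject Classification 2020:}\quad 35Q35; 35B44; 76N10.}

\vskip .3in

\section{Introduction and main results}

This paper deals with the equations
\begin{equation}\label{eq:system}
\begin{cases}
 \rho_t+\Div(\rho u)=0,\\[1mm]
 (\rho u)_t+\Div(\rho u\otimes u)+\nabla P(\rho)
   =\mu\Delta u+\nabla\bigl((\mu+\lambda(\rho))\Div u\bigr)
\end{cases}
\end{equation}
for the density $\rho\geq0$ and the velocity $u$ of a viscous gas in $\R^2$. Here $P(\rho)=\rho^\gamma$ with $\gamma>1$, and $\mu>0$ is constant. There is vacuum at infinity, and
\begin{equation}\label{eq:data}
 \rho|_{t=0}=\rho_0,\qquad \rho u|_{t=0}=\rho_0u_0 .
\end{equation}
The bulk viscosity is a constant plus a hump:
\begin{equation}\label{eq:law}
 \lambda(\rho)=\lambda_0+K\,b(\rho/\rho_*),\qquad \lambda_0\geq0,\quad K>0,\quad \rho_*>0,
\end{equation}
where the profile $b$ is any function such that
\begin{equation}\label{eq:b}
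 b\in C^1([0,\infty))\cap C^2((0,\infty)),\qquad b\geq0,\qquad
 0<\int_0^\infty\frac{b(s)}{s}\ds<\infty .
\end{equation}
Examples are $se^{-s}$, $s/(1+s^2)$, and every nonzero $b\geq0$ in $C_c^\infty(0,\infty)$. Bulk viscosities that are much larger than the shear viscosity in a limited range of densities do occur, for instance near a gas--liquid critical point \cite{Onuki}.

\medskip

For constant viscosities, weak solutions with large data go back to Lions \cite{Lions}. The large-data theory of strong solutions in two dimensions rests instead on the growth of $\lambda$. Vaigant and Kazhikhov \cite{VK} treated $\lambda=\rho^\beta$ with $\beta>3$. Jiu, Wang, and Xin \cite{JWX} allowed vacuum, and Huang and Li \cite{HL1,HL2} reached $\beta>4/3$. Fan, Jiang, Li, and L\"u \cite{FJLL} then covered general, possibly nonmonotone, laws whose primitive $\int_1^\rho\lambda(s)s^{-1}\ds$ grows like $\rho\log^\alpha\rho$ with $\alpha>1/2$. The linear law $\lambda=\rho$ was settled by Li, Liang, and Ye \cite{LLY} in the plane and by Fan, Huang, and Lei \cite{FHL} on the torus. These results leave open whether any growth is needed, or whether two-dimensional viscous gases are always regular, as incompressible fluids are.

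The classical breakdown results do not decide this. The theorems of Xin \cite{Xin} and Luo and Xin \cite{LX} for compactly supported densities exclude global solutions in inhomogeneous Sobolev spaces, without showing that the density becomes large. Vaigant's example \cite{Vaigant} involves an external force. In three dimensions, density blow-up was proved by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS} and extended in \cite{BCG,SWWZ}. Those solutions are perturbations of Euler implosions, and it is pointed out in \cite{SWWZ} that this mechanism fails in two dimensions.

\medskip

We show that the density can blow up in two dimensions with the polytropic pressure and with smooth, uniformly elliptic viscosities. We use the solution class of \cite{FJLL}, with the free exponents fixed. Write $L^p=L^p(\R^2)$, $\|\cdot\|_p=\|\cdot\|_{L^p}$, and $\bar x=(e+|x|^2)^{1/2}\log^2(e+|x|^2)$.

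\begin{definition}[Strong solution]\label{def}
A strong solution on $[0,T]$ is a pair $(\rho,u)$ that satisfies \eqref{eq:system} almost everywhere, attains \eqref{eq:data}, and has the regularity
\[
\begin{aligned}
 &\rho\in C([0,T];L^1\cap H^1\cap W^{1,4}),\qquad
 \bar x^{3/2}\rho\in L^\infty(0,T;L^1\cap H^1\cap W^{1,4}),\\
 &\rho u,\ \sqrt\rho\,u\in C([0,T];L^2),\qquad
 \nabla u,\ \bar x^{-1}u,\ \sqrt{t\rho}\,u_t\in L^\infty(0,T;L^2),\\
 &\nabla u\in L^2(0,T;H^1)\cap L^{5/4}(0,T;W^{1,4}),\qquad
 \sqrt t\,\nabla u\in L^2(0,T;W^{1,4}),\\
 &\sqrt\rho\,u_t,\ \sqrt t\,\nabla u_t,\ \sqrt t\,\bar x^{-1}u_t\in L^2(0,T;L^2).
\end{aligned}
\]
\end{definition}

\begin{theorem}[Finite-time blow-up]\label{TH}
Let $\gamma>1$, let $N\geq1$ be an integer, and let $b$ satisfy \eqref{eq:b}. There is $K_0=K_0(b,\gamma,N)$ with the following property. Let $\mu>0$, $\lambda_0\geq0$, $\rho_*>0$ and
\[
 K\geq K_0\,(2\mu+\lambda_0).
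\]
Then there are radially symmetric data $0\leq\rho_0\in C_c^N(\R^2)$, $u_0\in C_c^\infty(\R^2)$ for which the unique strong solution of \eqref{eq:system}--\eqref{eq:law} has a finite maximal time $T^*$. For some $C>0$ and $\vartheta\in(0,1/\gamma)$, and all $0\leq t<T^*$,
\begin{equation}\label{eq:rates}
 \frac{C^{-1}}{(T^*-t)^{\vartheta}}\leq\|\rho(t)\|_\infty\leq\frac{C}{(T^*-t)^{\vartheta}},
 \qquad
 \sup_{\{\rho(t)>0\}}|u(t)|\geq\frac{C^{-1}}{(T^*-t)^{(1-\vartheta)/2}} .
\end{equation}
The density stays bounded outside every neighborhood of the origin.
\end{theorem}

The constant $\lambda_0$ is arbitrary, so no constant lower bound on the bulk viscosity guarantees global regularity. If $b$ has compact support, the equations are those with constant viscosities at all large densities. Taking $\lambda_0=0$, $b(s)=s^\beta\chi(s)$, $\rho_*=n$ and $K=n^\beta$ gives the following counterpart of the global theorems.

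\begin{corollary}\label{cor}
Let $\gamma>1$, $\mu>0$, $\beta\geq1$, and let $0\leq\chi\in C_c^\infty([0,\infty))$ equal $1$ on $[0,1]$. For every sufficiently large $n$, system \eqref{eq:system} with $\lambda(\rho)=\rho^\beta\chi(\rho/n)$ has a strong solution whose density blows up in finite time.
\end{corollary}

For the law $\rho^\beta$ itself, the same data generate global solutions by \cite{FJLL,LLY}. The theorem does not settle the case of exactly constant viscosities, or the pure powers $\rho^\beta$ with $0<\beta<1$: the hump is essential to the proof. The data contain vacuum, and for a given law we obtain only finitely many derivatives of $\rho_0$.

\bigskip
\textbf{Methodology.}
The initial density consists of thin heavy rings $S_0,S_1,\dots$ that accumulate at the origin, separated by layers $F_0,F_1,\dots$ of very light gas. Each ring is much lighter than the previous one. The density of the layer $F_j$, between $S_j$ and $S_{j+1}$, is chosen so that it lies on the hump of $\lambda$ when $S_j$ is the innermost ring that moves by its own inertia.

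At that moment $F_j$ is almost incompressible, while the region inside $S_{j+1}$ is mostly filled with gas below the hump and is easy to compress. The layer therefore acts as a hydraulic lever: the product of radius and speed is nearly the same on its two sides, so $S_{j+1}$ speeds up as it approaches the origin. This is the effect behind Rayleigh's collapsing cavity \cite{Rayleigh}. Eventually the inertia of $S_{j+1}$ overcomes the viscosity of $F_j$, and the ring coasts. In suitable units its radius $z$ and inward speed $v$ obey
\[
 \dot z=-v,\qquad \dot v=z(\phi-zv),
\]
where $\phi$ is the area flux of the outer ring. The final speed is of order $\phi^{3/4}$. Since $3/4<1$, a fixed interval of normalized speeds is mapped into itself, and no parameter has to be tuned along the cascade.

In one step the time scale shrinks by a factor $\eps$, which tends to $0$ as $K\to\infty$, while the maximal density grows by an absolute factor $R$. The pressure is thus negligible as soon as $R^{2\gamma}\eps$ is small. This is why every $\gamma>1$ is allowed.

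The main tool is the transport identity for the viscosity primitive and the effective viscous flux, which goes back to \cite{KS,VK}. It is used in \cite{FJLL,LLY} to bound from below the dissipation needed to cross each density level. Here we build a flow that crosses infinitely many levels at a summable cost. Constructing blow-up from a self-repeating transfer between scales is an idea known from \cite{Tao,CMZ}, although the mechanisms there are different.

\medskip

Section~\ref{sec:prelim} contains the local theory, the Lagrangian identities and the initial data. Section~\ref{sec:apriori} states the bootstrap hypotheses and shows that, under them, the solution behaves like a chain of rings. Section~\ref{sec:transfer} analyzes one step of the cascade. Section~\ref{sec:proof} closes the bootstrap. The model ordinary differential equation is studied in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

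We rely on one result from the literature.

\begin{lemma}[{\cite[Theorem 1.2]{FJLL}}]\label{lem:FJLL}
Let $\mu>0$ and $\gamma>1$. Let $0\leq\lambda\in C^1([0,\infty))\cap C^2((0,\infty))$ satisfy $s|\lambda'(s)|\leq C(2\mu+\lambda(s))$ for $s>0$, and
\[
 \int_1^r\frac{2\mu+\lambda(s)}{s}\ds\geq c\,r\log(e+r)\qquad\text{for large }r,
\]
with some $c>0$. Let $\rho_0\geq0$ have positive mass, and let $\bar x^{3/2}\rho_0\in L^1\cap H^1\cap W^{1,4}$, $\nabla u_0\in L^2$ and $\sqrt{\rho_0}\,u_0\in L^2$. Then \eqref{eq:system}--\eqref{eq:data} has a unique global strong solution. For every finite $T$ it also satisfies $\nabla u\in L^1(0,T;L^\infty)$ and $\sqrt\rho\,(u_t+u\cdot\nabla u)\in L^2(0,T;L^2)$.
\end{lemma}

\begin{lemma}[Maximal solution]\label{lem:max}
For the law \eqref{eq:law} and data as in Lemma~\ref{lem:FJLL}, there is a unique strong solution on a maximal interval $[0,T^*)$, with the additional regularity stated there for $T<T^*$. If $T^*<\infty$, the density is unbounded on $[0,T^*)$. Radial data without swirl give a radial solution without swirl.
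\end{lemma}

\begin{proof}
For $n>\|\rho_0\|_\infty$, use a smooth cutoff to define $\lambda_n$ equal to $\lambda$ on $[0,n]$ and to $\rho^2$ on $[n+1,\infty)$. Lemma~\ref{lem:FJLL} gives a global solution for $\lambda_n$. It solves the original system up to the first time $T_n\in(0,\infty]$ at which its maximal density equals $n$.

Uniqueness for $\lambda_n$ also holds on finite intervals, because a solution on such an interval can be continued globally from almost any of its times. Hence these solutions agree where they overlap. Any strong solution of the original system has bounded density on compact time intervals, and so agrees with them. We take $T^*=\lim T_n$. The symmetry follows from uniqueness and invariance under rotations and reflections.
\end{proof}

\subsection*{Normalization}
Changing $\rho_*$ and $K$ by factors that depend only on $b$, we may assume $b(1)=1$. Put $\nu_0=2\mu+\lambda_0$. Measure density in units of $\rho_*$, length in units of $\ell$, and time in units of $\rho_*\ell^2/\nu_0$. Writing again $K$ for $K/\nu_0$, we obtain
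\[
 \nu(\rho):=2\mu+\lambda(\rho)=1+Kb(\rho),\qquad P(\rho)=\kappa\rho^\gamma,\qquad
 \kappa=\rho_*^{\gamma+1}\ell^2/\nu_0^2 .
\]
Since $\ell$ is free, so is $\kappa>0$. Radial flows without swirl depend on the viscosities only through $\nu$. We must therefore prove blow-up for every large $K$ and some $\kappa$. The viscosity primitive is
\[
 \theta(\rho)=\int_1^\rho\frac{\nu(s)}s\ds=\log\rho+K\int_1^\rho\frac{b(s)}s\ds .
\]
Note that $\log\theta^{-1}$ is $1$-Lipschitz.

\subsection*{Lagrangian identities}
We label a particle by $a=|x|^2/2$, where $x$ is its initial position, and regard $\rho_0$ as a function of $a$. Let $r(a,t)$ be its distance from the origin, and set
\[
 X=\frac{r^2}2,\quad J=X_a,\quad V=-r_t,\quad Q=rV=-X_t,\quad w=\frac Vr,\quad
 \mathrm dm=\rho_0\da .
\]
Thus $V$ is the inward speed, $\rho=\rho_0/J$, and $-\Div u=Q_a/J$. Let
\[
 \Pi=P+\nu\,\frac{Q_a}J,\qquad I(a,t)=\int_0^t\Pi(a,s)\ds,\qquad
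 D(a,t)=\int_0^a\nu\,\frac{Q_a^2}{J}\da'.
\]
The function $-\Pi$ is the effective viscous flux, and we call $I$ the impulse. It is continuous in $(a,t)$. The equations become
\[
 \partial_t\theta(\rho)=\Pi-P,\qquad \rho_0V_t=r\,\Pi_a .
\]
The second can be written $\rho_0(w_t-w^2)=\Pi_a$. Integration gives
\begin{align}
 \theta(\rho)-\theta(\rho_0)&=I-\int_0^tP\ds\qquad\text{where }\rho_0>0,\label{eq:theta}\\
 I(a_2,t)-I(a_1,t)&=\int_{a_1}^{a_2}\Bigl(w(t)-w(0)-\int_0^tw^2\ds\Bigr)\dm
 \qquad(0<a_1<a_2).\label{eq:impulse}
\end{align}
Outside a disc containing the support of $\rho$, the function $\Pi$ is constant in space and square integrable. Hence it vanishes there. For a Lipschitz function $\chi(a)$ we have the energy identity
\begin{equation}\label{eq:energy}
 \frac{\mathrm d}{\mathrm dt}\int\chi V^2\dm+2\int\chi\nu\frac{Q_a^2}J\da
 =-2\int\chi PQ_a\da-2\int\chi'\,\Pi Q\da .
\end{equation}
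Finally, $\nu\geq1$, $Q(0,t)=0$ and the Cauchy--Schwarz inequality give, for $a'\leq a$,
\begin{equation}\label{eq:point}
 |Q(a)-Q(a')|^2\leq\bigl(X(a)-X(a')\bigr)D(a),\qquad
 Q^2\leq XD,\qquad V^2\leq\frac D2,\qquad w^2\leq\frac{D}{4X}.
\end{equation}

\subsection*{Parameters}
Fix $M=10^6$ and $R=M^4$. For large $K$ put
\[
 \sigma=K^{-7/8},\qquad L=K\sigma=K^{1/8},\qquad \eps=\frac\sigma R,\qquad \alpha=\frac{\sigma}{R^2},
\]
\[
 g=\exp\Bigl(-K\int_0^1\frac{b(s)}s\ds\Bigr),\qquad q=1-g,\qquad d=\log\frac q\alpha .
\]
Then $g$ is exponentially small in $K$, and $d=O(\log K)=o(L)$. We take $K$ so large that
\begin{equation}\label{eq:K}
 q\geq\tfrac12,\qquad R^{2\gamma}\eps\leq\tfrac12,\qquad \eps<2^{-N-1}.
\end{equation}
A small number $\delta>0$ is chosen after $K$, and $\kappa=\delta^{3\gamma+3}$. The area, time, mass and energy scales of generation $j\geq0$ are
\[
 A_j=\alpha^j,\qquad \tau_j=\frac{\eps^j}{\delta},\qquad m_j=RL\tau_j,\qquad
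 E_j=\frac{m_jA_j}{\tau_j^2}=\frac{RLA_j}{\tau_j}=\delta LR^{1-j}.
\]

Constants $C$ depend only on $b$ and $\gamma$. Constants $C_K$, and those in $O_K(\cdot)$, may also depend on $K$, but not on $\delta$, the generation, or time. We choose $\delta$ so small that each of the finitely many terms $C_K\sqrt\delta$ below is at most $K^{-2}$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $K\to\infty$, uniformly in the generation, the label and time.

\begin{lemma}\label{lem:Y}
For all $s\in\R$,
\begin{equation}\label{eq:vol}
 0\leq\frac1{\theta^{-1}(s)}-ge^{-s}\leq CK .
\end{equation}
The function $Y(s)=\sum_{k\geq1}\alpha^k/\theta^{-1}(s-kd)$ satisfies $Y(s)\geq qe^{-s}$ for all $s$, and
\[
 Y(s)=(1+o(1))(e^{-s}+\alpha)\qquad\text{for }|s|\leq d .
\]
\end{lemma}

\begin{proof}
If $s=\theta(\rho)$, then $ge^{-s}=\rho^{-1}\exp\bigl(-K\int_0^\rho b(\zeta)\zeta^{-1}\,\mathrm d\zeta\bigr)$. By \eqref{eq:b}, $b(0)=0$ and the last integral is at most $C\rho$. This gives \eqref{eq:vol}.

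Since $\alpha e^d=q$, we have $\sum_{k\geq1}\alpha^kge^{kd-s}=qe^{-s}$. It remains to sum the differences in \eqref{eq:vol} for $|s|\leq d$. We have $\theta^{-1}=1+o(1)$ on $[-3d,3d]$ and $ge^{3d}=o(1)$. So $k=1,2$ contribute $(1+o(1))\alpha$. The terms with $k\geq3$ contribute at most $CK\alpha^3=o(\alpha)$.
\end{proof}

\subsection*{The initial data}
Let $f_j=\theta^{-1}(-jd)$ and $\ell_j=A_j/f_j$. Since $\theta(\rho)\leq\log\rho$ for $\rho\leq1$, and by \eqref{eq:vol},
\[
 (\alpha/q)^j\leq f_j\leq g^{-1}(\alpha/q)^j,\qquad gq^j\leq\ell_j\leq q^j .
\]
Define
\[
 a_j^-=\sum_{i\geq j}\ell_i+\sum_{i>j}\delta q^i,\qquad a_j^+=a_j^-+\delta q^j,\qquad
 S_j=[a_j^-,a_j^+],\qquad F_j=[a_{j+1}^+,a_j^-].
\]
The rings $S_j$ and the layers $F_j$ tile $(0,a_0^+]$, and $F_j$ has length $\ell_j$.

Fix a smooth function $\psi$ with $\psi=0$ on $(-\infty,0]$, $\psi=1$ on $[1,\infty)$, and $\psi'>0$ on $(0,1)$. Put $f_{-1}=0$ and
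\[
 \rho_0=f_j\ \text{ on }F_j,\qquad
 \rho_0=f_j+(f_{j-1}-f_j)\psi(\zeta)+c_j\psi'(\zeta)\ \text{ on }S_j,\qquad \zeta=\frac{a-a_j^-}{\delta q^j}.
\]
Set $\rho_0=0$ at $a=0$ and for $a\geq a_0^+$. The constant $c_j$ is determined by $\int_{S_j}\mathrm dm=m_j$. For small $\delta$ it lies in $(0,m_j/(\delta q^j)]$. The mass of $F_j$ is $A_j$, and
\begin{equation}\label{eq:rho0}
 \rho_0\leq C_K\delta^{-2}(\eps/q)^j\qquad\text{on }S_j\cup F_j .
\end{equation}
On the same set, $|\partial_a^k\rho_0|\leq C_{K,\delta,k}(\eps/q^{k+1})^j$. By \eqref{eq:K} this tends to $0$ as $j\to\infty$ for $k\leq N$. Hence $\rho_0\in C_c^N(\R^2)$.

We take a radial $u_0\in C_c^\infty$ with $u_0=-\delta x$ on the support of $\rho_0$, so that $w(a,0)=\delta$ there. From now on, $(\rho,u)$ is the solution given by Lemma~\ref{lem:max}.

\subsection*{Ring variables}
Let $\langle\cdot\rangle_i$ be the average over $S_i$ with respect to $\mathrm dm$. Define
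\[
 X_i=\exp\langle\log X\rangle_i,\qquad r_i=\sqrt{2X_i},\qquad w_i=\langle w\rangle_i,\qquad
 V_i=r_iw_i,\qquad Q_i=r_iV_i,
\]
\[
 \Omega_i=\delta+\int_0^t\langle w^2\rangle_i\ds,\qquad
 \eta_i=\langle(w-w_i)^2\rangle_i,\qquad \II_i=I(a_i^+,t)-I(a_i^-,t).
\]
These are continuous in time. By \eqref{eq:impulse} they satisfy exactly
\begin{equation}\label{eq:ring}
 \dot r_i=-V_i,\qquad \dot X_i=-Q_i,\qquad w_i=\Omega_i+\frac{\II_i}{m_i},\qquad
 \dot\Omega_i=w_i^2+\eta_i .
\end{equation}
We also write $D_i=D(a_i^+,t)$ and
\[
 \Gamma_i=\frac{A_i-(X_i-X_{i+1})}{\sigma A_i},
\]
which measures the compression of $F_i$.

\section{The a priori estimates}\label{sec:apriori}

Let $t_0=0$, and let $t_j$ be the first time at which $I(0,t)=jd$. We put $t_j=\infty$ if there is no such time. Only finitely many $t_j$ lie in a compact subinterval of $[0,T^*)$. We call $[t_j,t_{j+1}]$ stage $j$. For $t\geq t_i$ set
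\[
 \E_i(t)=\sup_{t_i\leq s\leq t}\int_0^{a_i^+}V^2(s)\dm+\int_{t_i}^tD_i\ds .
\]
The bootstrap hypotheses at a time of stage $j$ are
\begin{align}
 &X_i\leq3A_i,\qquad M^{-1}\leq\tau_iV_i/\sqrt{A_i}\leq M &&(0\leq i\leq j),\tag{H1}\label{H1}\\
 &|\rho-1|\leq M^2\sigma\quad\text{on }F_i &&(0\leq i\leq j),\tag{H2}\label{H2}\\
 &\E_i\leq5M^2E_i &&(0\leq i\leq j),\tag{H3}\label{H3}\\
 &|I(a,\cdot)-I(0,\cdot)|\leq1 &&(0\leq a\leq a_{j+1}^-),\tag{H4}\label{H4}\\
 &\|\rho\|_\infty\leq\delta^{-3}R^j .\tag{H5}\label{H5}
\end{align}
They hold strictly at $t=0$. Indeed, $a_0^-=1+Y(0)+o(1)=2+o(1)$, so $X_0$ and $\tau_0V_0$ equal $2+o(1)$. Also $\rho_0=1$ on $F_0$, $\E_0(0)=(4+o(1))E_0$, $I=0$, and \eqref{eq:rho0} holds.

\emph{Throughout Sections~\ref{sec:apriori} and~\ref{sec:transfer} we fix a time $t<T^*$ in stage $j$. We assume that the hypotheses of each stage $k\leq j$ hold on $[t_k,\min\{t,t_{k+1}\}]$.} Every conclusion then also holds at earlier times, with the corresponding stage.

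\begin{lemma}[Time and pressure]\label{lem:time}
For $i\leq j$ we have $t-t_i\leq3M\tau_i$ and $M^{-1}\leq\tau_iQ_i/A_i\leq3M$. Moreover,
\begin{equation}\label{eq:P}
 \int_0^t\|P\|_\infty\ds\leq\delta,\qquad \int_{t_i}^t\|P\|_\infty^2\ds\leq\frac\delta{\tau_i},\qquad
 |\log J+I|\leq C_K\quad\text{on }(0,a_0^+).
\end{equation}
\end{lemma}

\begin{proof}
The layer $F_i$ has mass $A_i$. So \eqref{H2} gives $X_i\geq X(a_i^-)\geq A_i/2$, and $1\leq r_i/\sqrt{A_i}\leq\sqrt6$. The first two claims follow from \eqref{H1}.

Stage $k$ thus lasts at most $3M\tau_k$, and $\|P\|_\infty\leq\delta^3R^{\gamma k}$ during it. Summing the geometric series with the help of \eqref{eq:K} gives the two integral bounds. The last bound follows from \eqref{eq:theta}, because $|\theta(\rho)-\log\rho|\leq CK$.
\end{proof}

The next lemma says that inertia is negligible inside $S_{j+1}$, so that the area of this region is a function of the impulse at the origin.

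\begin{lemma}[The core]\label{lem:core}
Let $h=I(0,t)-jd$. Then
\begin{equation}\label{eq:Theta}
 \Theta_j(t):=\int_0^{a_{j+1}^-}\Bigl(|w(t)|+\delta+\int_0^tw^2\ds\Bigr)\dm=o(1).
\end{equation}
Consequently, $I(a,t)=I(0,t)+o(1)$ for $a\leq a_{j+1}^-$. Furthermore, $|h|\leq d$ and
\begin{equation}\label{eq:core}
 X(a_{j+1}^-,t)=(1+o(1))A_j(e^{-h}+\alpha),\qquad X(a_i^-,t)\geq A_i/3\quad\text{for all }i\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
By the definition of $t_{j+1}$, we have $h\leq d$. On a layer $F_n$ with $n\geq j+1$, \eqref{eq:theta} and \eqref{H4} give $\theta(\rho)\leq(j+1-n)d+1$. By \eqref{eq:vol}, the variation of $X$ across $F_n$, which is $\int_{F_n}\rho^{-1}\dm$, is at least $e^{-1}gA_{j+1}q^{n-j-1}$. Summing over $n\geq i$,
\begin{equation}\label{eq:low}
 X(a_i^-,t)\geq\tfrac13A_{j+1}q^{i-j-1}\qquad(i\geq j+1).
\end{equation}
Together with \eqref{H2}, this proves the second statement in \eqref{eq:core}.

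Now apply \eqref{eq:low} during a stage $k\leq j$. Since $q\geq1/2$, it gives at every time of that stage
\[
 \int_0^{a_{j+1}^-}\frac{\mathrm dm}{X}\leq\Sigma_k:=C\,2^{j-k}\,\frac{m_{j+2}+A_{j+1}}{A_{k+1}} .
\]
Since $\eps^2/\alpha=\sigma$ and $L^2\sigma=K^{-5/8}$,
\[
 E_k\Sigma_k\leq C(2\eps)^{j-k}\bigl(L^2\sigma+L\delta\bigr)=(2\eps)^{j-k}o(1).
\]
By \eqref{eq:point}, \eqref{H3} and the Cauchy--Schwarz inequality,
\[
 \Theta_j(t)\leq C(E_j\Sigma_j)^{1/2}+C\delta(m_2+1)+C\sum_{k\leq j}E_k\Sigma_k=o(1).
\]
The statement about $I$ follows from \eqref{eq:impulse}, letting $a_1\to0$.

We now know that $\theta(\rho)=h-(n-j)d+o(1)$ on $F_n$ for $n\geq j+1$. These layers therefore contribute $(1+o(1))A_jY(h)$ to $X(a_{j+1}^-,t)$. By \eqref{eq:P}, the rings $S_n$ with $n\geq j+2$ contribute at most
\[
 C_K\delta q^je^{-jd-h}=C_K\delta A_je^{-h}=o(1)A_jY(h).
\]
Since $X(a_{j+1}^-,t)\leq X_j\leq3A_j$ and $Y(h)\geq qe^{-h}$, we must have $h\geq-d$. Lemma~\ref{lem:Y} completes the proof.
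\end{proof}

\begin{lemma}[Rings and layers]\label{lem:thin}
For $0\leq i\leq j+1$ and $a\in S_i$,
\begin{gather}
 |X(a)-X_i|\leq C_K\delta A_i,\qquad \rho(a)\leq C_K\delta^{-2}R^i,\label{eq:thin}\\
 A_i^{-1}|Q(a)-Q_i|^2+|V(a)-V_i|^2+A_i|w(a)-w_i|^2\leq C_K\delta D_i,\label{eq:osc}
\end{gather}
the last for almost every time. With the convention $t_{-1}=0$,
\begin{equation}\label{eq:eta}
 \int_{t_{i-1}}^tD_i\ds\leq CE_i,\qquad \int_{t_{i-1}}^t\eta_i\ds\leq\frac{C_K\delta}{\tau_i}.
\end{equation}
For $0\leq i\leq j$ and $a\in F_i$,
\begin{equation}\label{eq:layer}
 \rho(a)-1=\sigma\bigl(\Gamma_i+o(1)\bigr),\qquad I(a)=id+L\bigl(\Gamma_i+o(1)\bigr),\qquad |\Gamma_i|\leq M^2+1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $i\leq j+1$. Hypothesis \eqref{H3} for the index $\max\{i-1,0\}$ gives the first bound in \eqref{eq:eta}, as well as $\int_{S_i}V^2\dm\leq CE_i$. We have $X\geq A_i/3$ on $S_i$, and $m_iE_i/A_i=R^2L^2$. So \eqref{eq:point} yields
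\[
 \int_{S_i}\Bigl(|w(t)|+\delta+\int_{t_{i-1}}^tw^2\ds\Bigr)\dm\leq C_K .
\]
For $i\geq2$, the integral of $w^2$ over $S_i\times[0,t_{i-1}]$ is at most $\Theta_{i-2}(t_{i-1})=o(1)$. By \eqref{eq:impulse}, the oscillation of $I$ on $S_i$ is therefore at most $C_K$.

Also $|I(a_i^-,t)-id|\leq C_K$. This follows from \eqref{H2} and \eqref{eq:theta} if $i\leq j$, and from Lemma~\ref{lem:core} if $i=j+1$. By \eqref{eq:P}, $J$ is comparable to $e^{-id}=(\alpha/q)^i$ on $S_i$, up to factors $C_K$. Since $S_i$ has length $\delta q^i$, this and \eqref{eq:rho0} give \eqref{eq:thin}.

On $S_i$ we now have $A_i/3\leq X\leq C_KA_i$. Then \eqref{eq:osc} follows from \eqref{eq:point} and \eqref{eq:thin}, because $V=Q/\sqrt{2X}$ and $w=Q/(2X)$. Integration in time gives the second bound in \eqref{eq:eta}.

Let $i\leq j$. At all times up to $t$ we have $\int_{F_i}X^{-1}\dm\leq3/\alpha$, and $\E_0\leq C_K\delta$. By \eqref{eq:impulse} and \eqref{eq:point}, the oscillation of $I$ on $F_i$ is at most $C_K\sqrt\delta$. By \eqref{eq:theta}, the same is true of $\rho$. The variation of $X$ across $F_i$ is thus $A_i(\rho^{-1}+O_K(\sqrt\delta))$. By \eqref{eq:thin} it is also $A_i(1-\sigma\Gamma_i+O_K(\delta))$. Together with \eqref{H2}, this gives the first and third statements in \eqref{eq:layer}. The second follows from \eqref{eq:theta}, since $\theta(f_i)=-id$ and $\theta'(\rho)=(1+o(1))K$ for $|\rho-1|\leq M^2\sigma$.
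\end{proof}

\section{Transfer of velocity to the next ring}\label{sec:transfer}

We compare the motion of $S_{j+1}$ with the solution of an ordinary differential equation. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:ode}
There is an absolute constant $z_*$ with the following property. Let $\phi$ be measurable with $M^{-1}\leq\phi\leq3M$, and let
\begin{equation}\label{eq:ode}
 \dot z=-v,\qquad \dot v=z(\phi-zv),\qquad \dot\Gamma=\phi-zv,
\end{equation}
with $z(0)\geq z_*$, $|v(0)|\leq M^4$ and $|\Gamma(0)|\leq1$. Then, as long as $z>0$,
\[
 |\Gamma|\leq\frac{M^2}4,\qquad |v|\leq\frac M4\ \text{ if }z\leq1,\qquad
 v\geq\frac4M\ \text{ if }z\leq\tfrac12M^{-1/4}.
\]
\end{lemma}

\begin{proposition}\label{prop:transfer}
We have $|\Gamma_j|\leq M^2/3$ on $[t_j,t]$. If $t=t_{j+1}$, then in addition
\begin{equation}\label{eq:exit}
 X_{j+1}(t)=(2+o(1))A_{j+1},\qquad \frac3M\leq\frac{\tau_{j+1}V_{j+1}(t)}{\sqrt{A_{j+1}}}\leq\frac M3,
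\end{equation}
and $\tau_{j+1}|V_{j+1}|\leq\frac M3\sqrt{A_{j+1}}$ on the interval $[t-\tau_{j+1},t]$, which lies in stage $j$.
\end{proposition}

\begin{proof}
Measure time from $t_j$ in units of $\sigma\tau_j$, and call the new time $s$. Set
\[
 y=\frac{X_{j+1}}{\sigma A_j},\quad \xi=\frac{X_j-A_j}{\sigma A_j},\quad
 \omega=\sigma\tau_jw_{j+1},\quad \Omega=\sigma\tau_j\Omega_{j+1},\quad \phi=\frac{\tau_jQ_j}{A_j},
\]
\[
 \Gamma=\Gamma_j=y-\xi,\qquad z=\sqrt{2y},\qquad v=z\omega=\frac{\tau_{j+1}V_{j+1}}{\sqrt{A_{j+1}}} .
\]
The last equality uses $\eps^2=\sigma\alpha$. By Lemma~\ref{lem:time}, $M^{-1}\leq\phi\leq3M$.

By Lemma~\ref{lem:core}, $I(a_{j+1}^-)=jd+o(L)$. By \eqref{eq:layer}, $\II_{j+1}=L(\Gamma+o(1))$. Since $m_{j+1}=L\sigma\tau_j$, the identities \eqref{eq:ring} become
\begin{equation}\label{eq:scaled}
 \dot\xi=-\phi,\qquad \dot y=-2y\omega,\qquad \omega=\Omega+\Gamma+o(1),\qquad
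 \dot\Omega=\omega^2+\eta .
\end{equation}
Here $\eta\geq0$, and $\int\eta\ds=o(1)$ by \eqref{eq:eta}. At $s=0$, \eqref{eq:core} gives $y=(1+o(1))/\sigma$. Also $0\leq\Omega(0)=o(1)$: for $j\geq1$ this follows from $\Theta_{j-1}(t_j)=o(1)$, and for $j=0$ we have $\Omega(0)=\sigma$. At all times, \eqref{eq:core} gives $y\geq R^{-2}$.

Hypothesis \eqref{H3} provides two more bounds. First, $m_{j+1}\langle V^2\rangle_{j+1}\leq5M^2E_j$ and \eqref{eq:thin} give
\begin{equation}\label{eq:vcrude}
 |v|\leq3M^3 .
\end{equation}
Second, $\nu\geq K/2$ on $F_j$, so that $|Q(a_j^-)-Q(a_{j+1}^+)|^2\leq4A_jD_j/K$. Using \eqref{eq:osc} and $L/K=\sigma$, we obtain
\begin{equation}\label{eq:slip}
 \int|\phi-2y\omega|^2\ds\leq C .
\end{equation}

\emph{Step 1: large radius.} Let $\Lambda\geq z_*^2$ be a large constant, independent of $K$, and let $s_0$ be the first time at which $y=\Lambda$. Consider times before $s_0$. Then $|\omega|\leq C\Lambda^{-1/2}$ by \eqref{eq:vcrude}. Since $|\Gamma|\leq M^2+1$, we have $y\geq\max\{\Lambda,\xi-C\}$ and $\xi\geq\Lambda-C$. Hence
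\[
 \int\omega^2\ds\leq\int\frac{\phi^2+|\phi-2y\omega|^2}{2y^2}\ds
 \leq C\int\frac{-\dot\xi}{y^2}\ds+\frac C{\Lambda^2}\leq\frac C\Lambda .
\]
We fix $\Lambda$ so large that, for large $K$, both $|\omega|$ and $\Omega$ are at most $1/4$. Then $|\Gamma|\leq1$ before $s_0$, by \eqref{eq:scaled}. If $s_0$ has not been reached by time $t$, the first assertion is proved.

\emph{Step 2: bounded radius.} After $s_0$ we have $-C\leq\xi\leq\Lambda+1$ and $\dot\xi\leq-1/M$. The remaining time interval therefore has length at most $C$. On it, $R^{-2}\leq y\leq C$ and $|\omega|\leq C$.

Put $\tilde v=z(\Omega+\Gamma)$. Then $\tilde v=v+o(1)$, and \eqref{eq:scaled} gives
\[
 \dot z=-\tilde v+o(1),\qquad \dot\Gamma=\phi-z\tilde v+o(1),\qquad
 \dot{\tilde v}=z(\phi-z\tilde v)+z\eta+o(1).
\]
Thus $(z,\tilde v,\Gamma)$ is a bounded solution of \eqref{eq:ode} up to errors that are $o(1)$ in $L^1$. By Gronwall's inequality, it is uniformly $o(1)$-close to the exact solution with the same $\phi$ and the same values at $s_0$. Since $z\geq1/R$, the radius of the exact solution stays positive, and Lemma~\ref{lem:ode} applies. This proves $|\Gamma|\leq M^2/3$.

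\emph{Step 3: the end of the stage.} If $t=t_{j+1}$, then $h=d$ in \eqref{eq:core}, and $e^{-d}=\alpha/q$. This gives the first statement in \eqref{eq:exit}. So the final value of $z$ is $(2+o(1))/R<\frac14M^{-1/4}$, and Lemma~\ref{lem:ode} gives the second statement.

The interval $[t-\tau_{j+1},t]$ has length $1/R$ in the new time. By \eqref{eq:vcrude}, going backward from $t$ for this length of time keeps $z\leq(3+3M^3)/R<1/2$. The interval therefore lies after $s_0$, and Lemma~\ref{lem:ode} gives $|v|\leq M/3$ on it.
\end{proof}

\section{Proof of Theorem \ref{TH}}\label{sec:proof}

We keep the assumptions of Section~\ref{sec:apriori}. We show that \eqref{H1}--\eqref{H5} hold with strict inequalities at time $t$. We also show that, if $t=t_{j+1}$, the hypotheses of stage $j+1$ hold strictly at that time.

\medskip
\emph{Hypothesis \eqref{H1}.} By \eqref{eq:exit}, or by the initial data if $i=0$, at time $t_i$ we have
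\[
 X_i=(2+o(1))A_i,\qquad 3/M\leq\tau_iV_i/\sqrt{A_i}\leq M/3 .
\]
This includes the new index $i=j+1$ when $t=t_{j+1}$. Let $i\leq j$. Then $X_i$ decreases after $t_i$. The endpoints of $S_i$ belong to $F_i$ and $F_{i-1}$, except that $I(a_0^+)=0$. So \eqref{eq:layer} gives $|\II_i|\leq5M^2L$ on $[t_i,t]$. By \eqref{eq:ring},
\[
 V_i=r_i\Omega_i+\frac{r_i\II_i}{m_i},\qquad
 \frac{\mathrm d}{\mathrm dt}(r_i\Omega_i)=-\dot r_i\frac{\II_i}{m_i}+r_i\eta_i .
\]
Since $r_i$ is decreasing and at most $\sqrt{6A_i}$, we obtain from \eqref{eq:eta}
\[
 \frac{\tau_i}{\sqrt{A_i}}\,|V_i(t)-V_i(t_i)|\leq\frac{15\sqrt6\,M^2}{R}+o(1)\leq\frac1M .
\]
Thus \eqref{H1} is strict.

\medskip
\emph{Hypothesis \eqref{H2}.} Proposition~\ref{prop:transfer} gives $|\Gamma_i|\leq M^2/3$ during stage $i$. If $i<j$, then by Lemma~\ref{lem:time} the change of $\Gamma_i$ after $t_{i+1}$ is at most
\[
 \frac1{\sigma A_i}\Bigl(\frac{3MA_i}{\tau_i}\cdot3M\tau_{i+1}+3A_{i+1}\Bigr)=\frac{9M^2}R+\frac3{R^2}\leq1 .
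\]
By \eqref{eq:layer}, \eqref{H2} is strict for $i\leq j$. If $t=t_{j+1}$, Lemma~\ref{lem:core} gives $\theta(\rho)=o(1)$ on $F_{j+1}$. Hence $|\rho-1|\leq1/K<\sigma$ there.

\medskip
\emph{Hypothesis \eqref{H3}.} Let $1\leq i\leq j$, or let $i=j+1$ and $t=t_{j+1}$. Let $\chi$ equal $1$ on $[0,a_i^+]$, decrease linearly to $0$ across $F_{i-1}$, and vanish beyond. We integrate \eqref{eq:energy} from a time $s_*\in[t_i-\tau_i,t_i]$ chosen so that
\[
 D_{i-1}(s_*)\leq5M^2E_{i-1}/\tau_i .
\]

We first bound the initial term. The support of $\chi$, with $S_i$ removed, has mass at most $2m_{i+1}+2A_{i-1}=o(\tau_i)$. By \eqref{eq:point}, it contributes $o(E_i)$. On $S_i$ we use \eqref{eq:osc} and the last assertion of Proposition~\ref{prop:transfer} for stage $i-1$. Altogether,
\[
 \int\chi V^2(s_*)\dm\leq2(M/3)^2E_i+o(E_i)\leq M^2E_i .
\]

The two terms containing $P$ on the right of \eqref{eq:energy} are bounded by $C\|P\|_\infty(A_{i-1}D_{i-1})^{1/2}$. By \eqref{eq:P}, their time integral is at most $C\sqrt\delta\,E_i$.

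On $F_{i-1}$ we have $\ell_{i-1}J=A_{i-1}/\rho$ and $\nu\rho=(1+o(1))K$. We also have
\[
 \Bigl(\int_{F_{i-1}}|Q_a|\da\Bigr)^2\leq\frac{4A_{i-1}D_{i-1}}K .
\]
The remaining term in \eqref{eq:energy} is therefore
\[
 \frac2{A_{i-1}}\int_{F_{i-1}}\nu\rho\,QQ_a\da\leq\frac{2K}{A_{i-1}}\,Q(a_{i-1}^-)^2+o(1)D_{i-1}.
\]
We have $t-s_*\leq4M\tau_i$ and $Q_{i-1}\leq3MA_{i-1}/\tau_{i-1}$. By \eqref{eq:osc}, the time integral of the right-hand side is at most
\[
 144M^3K\eps\,\frac{A_{i-1}}{\tau_{i-1}}+o(E_i)=\Bigl(\frac{144M^3}R+o(1)\Bigr)E_i\leq E_i .
\]
Hence $\E_i(t)\leq\frac32(M^2+2)E_i<5M^2E_i$.

For $i=0$ we take $\chi=1$ on $[0,a_0^+]$ and $s_*=0$. There is no boundary term, because $\Pi(a_0^+)=0$. The same treatment of the pressure gives $\E_0(t)\leq7E_0$.

\medskip
\emph{Hypotheses \eqref{H4} and \eqref{H5}.} Lemma~\ref{lem:core} makes \eqref{H4} strict, and the version for stage $j+1$ concerns a smaller set of labels. For $a\leq a_{j+1}^-$ we have $\rho\leq C_K\rho_0e^{(j+1)d}\leq C_K\delta^{-2}R^j$, by \eqref{eq:P} and \eqref{eq:rho0}. The other rings and layers are covered by \eqref{eq:thin} and \eqref{H2}. So $\|\rho\|_\infty\leq C_K\delta^{-2}R^j<\delta^{-3}R^j$.

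\medskip
\emph{Conclusion.} All quantities in the hypotheses are continuous in time. Arguing stage by stage, we conclude that \eqref{H1}--\eqref{H5} hold on all of $[0,T^*)$. Lemma~\ref{lem:time} with $i=0$ gives $T^*\leq3M\tau_0<\infty$. By Lemma~\ref{lem:max} the density is unbounded, so \eqref{H5} forces every $t_j$ to be finite.

During stage $j$, the quantity $X_j/A_j$ decreases from $2+o(1)$ to $1+o(1)$ at a rate at most $3M/\tau_j$. So the stage lasts at least $\tau_j/(4M)$. Therefore
\[
 \frac{\tau_{j+1}}{4M}\leq T^*-t\leq3M\tau_j\qquad\text{for }t\in[t_j,t_{j+1}].
\]
At such a time the ring $S_j$ has mass $m_j$ and lies in $\{X\leq4A_j\}$. With \eqref{H1} and \eqref{H5}, this gives
\[
 \frac{RL}{4\delta}\,R^j\leq\|\rho(t)\|_\infty\leq\delta^{-3}R^j,\qquad
 \sup_{S_j}|V|\geq\frac{\sqrt{A_j}}{2M\tau_j}=\frac{\delta}{2M}(R\eps)^{-j/2}.
\]
These are the estimates \eqref{eq:rates} with $\vartheta=\log R/\log(1/\eps)$. By \eqref{eq:K}, $\vartheta<1/\gamma$.

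Finally, fix $i$. For $t\geq t_i$, all labels $a\leq a_i^+$ lie in $\{X\leq4A_i\}$. On the finitely many remaining rings and layers, the density is bounded by \eqref{eq:thin} and \eqref{H2}. Since $A_i\to0$, the density blows up only at the origin. Undoing the normalization completes the proof of Theorem~\ref{TH}. \qed

\appendix
\section{Proof of Lemma \ref{lem:ode}}\label{app}

Write $z_0=z(0)$. We first consider $0\leq s\leq1$. As long as $z_0/2\leq z\leq2z_0$, the equation $\dot v=-z^2v+z\phi$ gives
\[
 |v(s)|\leq M^4e^{-z_0^2s/4}+\frac{24M}{z_0}.
\]
If $z_*$ is large, it follows that $|z-z_0|\leq1$ on $[0,1]$ and $\int_0^1|zv|\ds\leq49M$. Hence $|\Gamma|\leq53M$ on $[0,1]$. Moreover,
\[
 v(1)=v(0)e^{-\int_0^1z^2}+\int_0^1z\phi\,e^{-\int_s^1z^2}\ds,
\]
so $0<z(1)v(1)<6M$ for large $z_*$.

The inequalities $0<zv\leq6M$ persist for $s\geq1$. Indeed,
\[
 \frac{\mathrm d}{\mathrm ds}(zv)=z^2(\phi-zv)-v^2
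\]
is positive when $v=0$ and negative when $zv=6M$. In particular, $z$ is decreasing for $s\geq1$.

\emph{Upper bound for $v$.} When $z=M^{1/4}$ we have $v\leq6M^{3/4}$. Afterwards,
\[
 \frac{\mathrm d}{\mathrm ds}v^2\leq6Mzv=-3M\frac{\mathrm d}{\mathrm ds}z^2 .
\]
Hence $v^2\leq39M^{3/2}$, and $v\leq7M^{3/4}\leq M/4$.

\emph{Lower bound for $v$.} If $z\leq M^{-1/4}$ and $v\leq\frac12M^{-3/4}$, then $\phi-zv\geq1/(2M)$. Therefore
\[
 \frac{\mathrm d}{\mathrm ds}v^2\geq-\frac1{2M}\frac{\mathrm d}{\mathrm ds}z^2>0 .
\]
While $z$ decreases from $M^{-1/4}$ to $z_1=\frac12M^{-1/4}$, this would increase $v^2$ by at least $\frac38M^{-3/2}$. So $v$ reaches $\frac12M^{-3/4}$ before $z$ reaches $z_1$, and it cannot fall below this level afterwards. Thus $v\geq\frac12M^{-3/4}\geq4/M$ for $z\leq z_1$. In particular, at most a time $M^{1/2}$ is spent in $0<z\leq z_1$.

\emph{Bound for $\Gamma$.} The function $\omega=v/z$ satisfies $\dot\omega=\omega^2+\dot\Gamma$, and $0<\omega\leq6M/z^2$ for $s\geq1$. Since $\omega\ds=-\mathrm dz/z$, we have $\int_1^s\omega^2\leq3M/z(s)^2$. Consequently,
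\[
 |\Gamma(s)-\Gamma(1)|\leq\frac{15M}{z(s)^2}\leq60M^{3/2}\qquad\text{while }z\geq z_1 .
\]
For $z\leq z_1$, the bound $|\dot\Gamma|\leq6M$ adds at most $6M^{3/2}$. Altogether, $|\Gamma|\leq53M+66M^{3/2}\leq M^2/4$. \qed

\end{document}
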